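# Smooth self-similar Euler implosions: a short proof without a non-degeneracy condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merle, Raphaël, Rodnianski and Szeftel constructed smooth self-similar imploding profiles for the isentropic Euler equations along a sequence of speeds, assuming that a certain series $S_\infty(d,\ell)$ does not vanish. We give a short, self-contained proof of their theorem and remove that assumption. The result holds in every dimension $d\ge2$ and for every adiabatic exponent $\gamma>1$ other than $1+2/d$. The proof uses no estimates of high-order Taylor coefficients and no numerical computation.

## 1. The result

Let $d\ge2$, $\gamma>1$ and $\ell=2/(\gamma-1)$. A self-similar profile of speed $r>1$ is a solution on $\mathbb R^d$ of

$$
\ell(r-1)\rho+z\cdot\nabla\rho+\operatorname{div}(\rho u)=0,\qquad
(r-1)u+(z+u)\cdot\nabla u+\nabla\rho^{\gamma-1}=0. \tag{1}
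$$

For radial profiles write $u=-wz$ and $\rho^{\gamma-1}=\frac\ell2|z|^2\sigma^2$. The critical speed is

$$
r_c=\frac{d+\ell}{\ell+\sqrt d}\quad(\ell<d),\qquad r_c=1+\frac{d-1}{(1+\sqrt\ell)^2}\quad(\ell>d).
$$

**Theorem.** *Let $d\ge2$ and $\ell\in(0,\infty)\setminus\{d\}$. There is a strictly increasing sequence of speeds $r$, converging to $r_c$, for each of which (1) has a radial solution that is real-analytic on $\mathbb R^d$ and has $\rho>0$. As $|z|\to\infty$, this solution satisfies $(\sigma,w)\to P_4=(0,0)$. More precisely, for some $\rho_*>0$,*

$$
\rho\sim\rho_*|z|^{-\ell(r-1)},\qquad u=O(|z|^{1-r}).
$$

### Previous results

The main theorem of Merle, Raphaël, Rodnianski and Szeftel [1] gives such a sequence of $C^\infty$ profiles under two further hypotheses: $\ell$ lies in an explicit set $\mathcal O_d\subset(0,\infty)\setminus\{d\}$, and $S_\infty(d,\ell)\ne0$. The second is checked numerically for particular parameters. Their proof controls the Taylor coefficients at the sonic point up to an order that tends to infinity as $r\uparrow r_c$.

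For $d=3$, Buckmaster, Cao-Labora and Gómez-Serrano [2] obtained one profile for every $\gamma>1$, and a sequence for $\gamma=7/5$. Shao, Wang, Wei and Zhang [3] obtained a sequence for $d=\ell=3$. Both works use computer assistance.

Kristiansen and Szmolyan [4] streamlined the local mechanism of [1] for general saddle-node unfoldings. They assume a small nonlinearity and a nonzero $S_\infty$, and also proceed through coefficient estimates; see also [5].

### What is new

The theorem above drops both hypotheses of [1], so it contains the main theorem of [1]. The proof replaces coefficient asymptotics by the following argument.

Two distinguished solutions reach the sonic point from opposite sides: the solution regular at $z=0$, and the separatrix of a nearby saddle. Their singularities there are measured by analytic functions $A_{\rm in}$ and $A_{\rm sep}$ of the speed. At the $n$-th resonance,

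$$A_{\rm in}=(-1)^nA_{\rm sep}.$$

A compactness argument shows that, near $r_c$, the function $A_{\rm sep}$ vanishes either nowhere or everywhere. In the first case $A_{\rm in}$ has a zero between any two consecutive resonances. In the second it has a zero at every resonance. Either way, we get infinitely many smooth crossings of the sonic point. A parity argument selects infinitely many that continue to $P_4$.

The phase plane is Guderley's [6], and shooting between resonances comes from [1]. The idea of examining the separatrix at the node comes from Rousseau [7, 8]. She showed that a divergent center manifold forces the separatrix to be singular there, and Lemma 3 is a version of that fact. Unfoldings in which an analytic invariant curve persists are studied in [9]. We use no result from [1]–[9].

As in [1], the case $\ell=d$ is excluded. We do not address the repulsivity estimates, which are separate statements in [1].

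### Tools

Besides basic ODE theory and complex and functional analysis, we use the classical Briot–Bouquet theorem [10, Ch. 11], in the case of a saddle. Its usual majorant proof is uniform in parameters.

**(BB)** *Let $G(x,y,t)$ be real-analytic near $(0,0,t_0)$, with $G(0,0,t)=0$ and $G_y(0,0,t_0)<0$. For $t$ near $t_0$, the equation $xy'=G$ has exactly one solution that is holomorphic at $x=0$ and vanishes there. This solution is real-analytic in $(x,t)$.*

Analyticity at an endpoint of an interval means analyticity in a neighborhood of that endpoint.

## 2. Reduction to one scalar equation

Put $m=d-1$, $\delta=r-1$, $w=\ell\delta\xi$ and $U=\sigma^2$. Define four polynomials in $\xi$:

$$
v=1-\ell\delta\xi,\qquad L=d\xi-1,\qquad q=(1-m\xi)v+\delta\xi,\qquad k=v-\delta L .
$$

Note that $q+vL=\xi(v+\delta)$. A dot denotes $d/d\log|z|$ and a prime denotes $d/d\xi$.

With $p=1+\dot U/(2U)$, the two equations (1) read $vp=\delta(\dot\xi+L)$ and $Up=\delta v(\dot\xi+L)+\delta q$. Equivalently,

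$$
\delta(\dot\xi+L)=vp,\qquad (U-v^2)\,p=\delta q. \tag{2}
$$

Off the sonic line $U=v^2$ this is the planar system

$$
\dot\xi=\frac{LU-\xi v(v+\delta)}{v^2-U},\qquad \dot U=-2U\,\frac{v^2+\delta q-U}{v^2-U}, \tag{3}
$$

which also makes sense for $\delta=0$.

### The slope as unknown

Our unknown is $y=-U'/(2U)$. If we write $U=v^2+qN$, then (3) gives $\dot\xi=v/N-L$ and $\dot U/(2U)=\delta/N-1$. Hence

$$
N=\frac{\delta+vy}{1+Ly},\qquad U=v^2+qN,\qquad \dot\xi=\frac{k}{\delta+vy}. \tag{4}
$$

Since $\partial_yN=k/(1+Ly)^2$, the identity $U'=-2yU$ becomes

$$
-qk\,y'=P, \tag{5}
$$

where

$$
P=2v(vy-\ell\delta)(1+Ly)^2+(q'+2qy)(\delta+vy)(1+Ly)-qy\big[\ell\delta(1+Ly)+d(\delta+vy)\big].
$$

Conversely, let $\delta>0$, and let $y>0$ be an analytic solution of (5) on an interval where $v,L,k>0$. Then (4) defines $U$ and $\log|z|$ as analytic functions of $\xi$, with $\dot\xi>0$. We have $U'=-2yU$, so $U$ is positive if it is positive at one point. In that case $p=1-y\dot\xi=\delta/N$, and (2) holds, **including at the zeros of $q$**.

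### The sonic point

Parametrize the speed by $t\in[0,t_c]$, where $t_c=\min(\sqrt\ell,\ell/\sqrt d)$, by setting

$$
\delta=\frac{mt}{(1+t)(\ell+t)},\qquad \xi_0=\frac{\ell+t}{m\ell}.
$$

Then $\delta$ increases strictly from $0$ to $r_c-1$. Substitution gives, at $\xi=\xi_0$,

$$
q=0,\qquad v=\frac1{1+t},\qquad L=\frac{\ell+dt}{m\ell},
$$

$$
a:=-q'=\frac{m(\ell-t^2)}{(1+t)(\ell+t)},\qquad b:=k=\frac{\ell^2-dt^2}{\ell(1+t)(\ell+t)} .
$$

Both $a$ and $b$ are positive for $t<t_c$. Since $\ell\ne d$, exactly one of them vanishes at $t_c$.

With $x=\xi-\xi_0$, equation (5) is

$$
x\,(a-m\ell\delta x)\,\big(b-(\ell+d)\delta x\big)\,y'=P(x,y,t). \tag{6}
$$

At $x=0$ we have

$$
P(0,y,t)=(1+Ly)\big[2v(vy-\ell\delta)(1+Ly)-a(\delta+vy)\big]. \tag{7}
$$

For $0<t\le t_c$ the bracket is a convex quadratic in $y$, negative at $y=0$. It therefore has a unique positive zero $y_0(t)$, which is simple and analytic in $t$. The point $(0,y_0)$ corresponds to the sonic point $P_2$ of [1].

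For $0<t<t_c$, equation (6) has the form $xy'=G(x,y,t)$ with $G$ analytic near $x=0$. Writing (7) as $(1+Ly)^2[2v(vy-\ell\delta)-aN]$, we find

$$
\mu(t):=G_y(0,y_0,t)=\frac{2v^2(1+Ly_0)^2}{ab}-1. \tag{8}
$$

This exponent is positive, because the bracket in (7) has positive derivative at $y_0$. It has a pole at $t_c$, so it increases strictly to $+\infty$ for $t$ near $t_c$.

We shall use the following remark three times.

> **(∗)** Suppose a solution of (6) stays, as $x\to0$ from one side, in a compact interval on which $P(0,y,t)$ has the sign of $y-y_0$. Then $y\to y_0$.

Indeed, outside any neighborhood of $y_0$, and for small $|x|$, the solution moves toward $y_0$ at a rate at least $c/|x|$ as $|x|$ decreases. This rate is not integrable.

### The inner solution

Let $J=(1/d-\xi_0,\,0)$. For $x\in J$ and $0\le t\le t_c$ we have $v,L,q,k>0$ and $q'<0$.

**Lemma 1.** *For $0\le t\le t_c$, equation (6) has a positive solution $y_{\rm in}$ on $J$ that is analytic in $(x,t)$ and bounded as $x\uparrow0$. For $t>0$ it tends to $y_0$ as $x\uparrow0$, and the corresponding profile is analytic at $z=0$, with $\rho(0)>0$.*

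*Proof.* With $s=1/U$, the orbits of (3) satisfy

$$
s\frac{d\xi}{ds}=\frac{s\,\xi v(v+\delta)-L}{2\big(1-s(v^2+\delta q)\big)}. \tag{9}
$$

At $(s,\xi)=(0,1/d)$ the right side vanishes and has $\xi$-derivative $-d/2$. By (BB) there is a solution $\xi=1/d+c_1s+\cdots$, analytic in $(s,t)$. Here

$$c_1=\frac{v(v+\delta)}{d(d+2)}\Big|_{\xi=1/d}>0.$$

So $y_{\rm in}=(2s\,d\xi/ds)^{-1}$ is a positive solution of (5) near the left end of $J$.

On $J$ we have $P|_{y=0}=\delta(q'-2\ell v)$. This is negative if $\delta>0$ and identically zero if $\delta=0$, so $y_{\rm in}$ stays positive. The coefficient of $y^3$ in the cubic $P$ is $2vL(vL+q)$, which is positive on $J\cup\{0\}$. Hence $y'<0$ for large $y$. Thus $y_{\rm in}$ exists on all of $J$, is bounded as $x\uparrow0$, and depends analytically on $t$. For $t>0$ it tends to $y_0$ by (∗).

Finally, along this orbit $\dot s/s=2+O(s)$ is analytic in $s$. Therefore $|z|^2=se^{h(s)}$ with $h$ analytic. It follows that $s$, $\xi$ and $|z|^2U=e^{h(s)}>0$ are analytic functions of $|z|^2$ near $0$. ∎

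## 3. The amplitude of the singularity

Consider an analytic equation $xy'=G(x,y,t)$, with $t$ in an interval. Assume that $G(0,y_0(t),t)=0$ and that $\mu(t)=G_y(0,y_0(t),t)$ is positive and nonconstant.

A *left branch* is a solution for small $x<0$ that is analytic in $(x,t)$ and tends to $y_0(t)$ as $x\to0$, for each $t$. A *right branch* is defined in the same way for $x>0$.

**Lemma 2.** *Each branch $y$ has a real-analytic amplitude $A(t)$ with the following properties.*

**(a)** *$A(t)=0$ if and only if $y(\cdot,t)$ extends analytically across $x=0$.*

**(b)** *If $\mu\notin\mathbb N$, there is a unique analytic solution $y_{\rm an}$ with $y_{\rm an}(0)=y_0$, and*

$$
y-y_{\rm an}=\Big(\frac{A}{\sin\pi\mu}+o(1)\Big)|x|^\mu\qquad(x\to0).
$$

**(c)** *If $\mu=n\in\mathbb N$, the amplitudes of any left branch and any right branch satisfy $A_{\rm left}=(-1)^nA_{\rm right}$.*

*Proof.* Translate so that $y_0=0$, and work near a fixed $t_0$. Let $n$ be a positive integer nearest to $\mu(t_0)$. For $t$ near $t_0$, the exponent $\mu(t)$ equals no integer other than possibly $n$.

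Let $X=x\partial_x+G\partial_y$. We first construct the classical Poincaré–Dulac coordinate: analytic functions $\Phi(x,y,t)$ and $\beta(t)$ with

$$
X\Phi=\mu\Phi+\beta x^n,\qquad \Phi(0,0,t)=0,\qquad \Phi_y(0,0,t)=1. \tag{10}
$$

We have

$$
(X-\mu)x^iy^j=\big(i+(j-1)\mu\big)x^iy^j+jG_x(0,0,t)\,x^{i+1}y^{j-1}+\text{terms of higher degree}.
$$

The number $i+(j-1)\mu$ can vanish only for the monomials $y$ and $x^n$. Start from $y$ and remove error terms in order of increasing degree, and of increasing $i$ within each degree. For any $M>n$, finitely many steps give a polynomial $\Phi_0$, with coefficients analytic in $t$, such that

$$(X-\mu)\Phi_0=\beta x^n+E,\qquad E=O(|(x,y)|^M).$$

The eigenvalues of $X$ at the origin are $1$ and $\mu$. So, in a suitable norm, its backward flow satisfies $|\varphi_{-\tau}(\zeta)|\le e^{-c\tau}|\zeta|$ on a small ball in $\mathbb C^2$, uniformly for complex $t$ near $t_0$. Choose $M$ with $cM>\mu(t_0)+1$. Then the integral in

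$$
\Phi=\Phi_0-\int_0^\infty e^{\mu\tau}\,E\circ\varphi_{-\tau}\,d\tau
$$

converges uniformly. Integration by parts shows that $X-\mu$ maps it to $E$. This proves (10).

Along a branch, $Y=\Phi(x,y(x,t),t)$ solves $xY'=\mu Y+\beta x^n$. Hence

$$
K=|x|^{-\mu}\big((\mu-n)Y+\beta x^n\big)
$$

is independent of $x$. Evaluating at a fixed small $x$ shows that $K$ is analytic in $t$. Set

$$A=K\,\frac{\sin\pi\mu}{\mu-n}.$$

The last factor extends analytically to $\mu=n$ and is nonzero for $t$ near $t_0$.

If $\mu\neq n$, then

$$Y=\frac{K|x|^\mu-\beta x^n}{\mu-n}.$$

If $\mu=n$, then

$$Y=x^n(\text{const}+\beta\log|x|),\qquad K=(\operatorname{sgn}x)^n\beta.$$

Since $(x,\Phi)$ are analytic coordinates and $\Phi_y(0,0,t)=1$, these formulas give (a), (b) and (c). Property (b) determines $A$ on a dense set of $t$, so the local definitions agree. ∎

By Lemma 1, $y_{\rm in}$ is a left branch for $0<t<t_c$. We call its amplitude $A_{\rm in}$.

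## 4. The separatrix

In this section $t$ is close to $t_c$. Set

$$\varepsilon=\frac{a}{m\ell\delta}\quad(\ell>d),\qquad \varepsilon=\frac{b}{(\ell+d)\delta}\quad(\ell<d).$$

Then $\varepsilon(t)$ is analytic, positive for $t<t_c$, and zero at $t_c$. Dividing (6) by a positive analytic function of $(x,t)$ gives

$$
x(\varepsilon-x)\,y'=F(x,y,t), \tag{11}
$$

where $F$ is a cubic polynomial in $y$ with coefficients analytic near $(x,t)=(0,t_c)$.

At $(0,t_c)$, either $a=0$, or $k=0$ and hence $\delta+vy=\delta(1+Ly)$. In both cases the bracket in (7) is divisible by $1+Ly$. So, with $y_c=y_0(t_c)$,

$$
F(0,y,t_c)=c\,(1+Ly)^2(y-y_c),\qquad c>0.
$$

We can therefore fix a small closed disc $B\subset\{\operatorname{Re}y>0\}$ centered at $y_c$, and then a small $R>0$, such that the following hold for $|x|\le2R$ and $t$ near $t_c$:

1. On $\partial B$, the quotient $F/(y-y_c)$ is nonzero and has argument in $(-\pi/4,\pi/4)$.
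2. For real $x,t$ and real $y\in B$, the derivatives $F_y$, $F_{yy}$ and $F_{yyy}$ have a positive lower bound.

By property 1 and the argument principle, $F(x,\cdot,t)$ has exactly one zero in $B$. Also, **the vector fields $-F$ and $-e^{i\pi/4}F$ point into $B$ along $\partial B$.**

Let $t<t_c$. Write (11) as $(x-\varepsilon)y'=-F/x$ and apply (BB) at $x=\varepsilon$. This gives a unique solution $y_{\rm sep}$ that is holomorphic at $\varepsilon$ and has $y_{\rm sep}(\varepsilon)\in B$. It is real, and analytic in $(x,t)$. As $x$ decreases to $0$ it stays in $B$, so it tends to $y_0$ by (∗). Thus $y_{\rm sep}$ is a right branch. We call its amplitude $A_{\rm sep}$.

**Lemma 3.** *If $t<t_c$ is close enough to $t_c$ and $A_{\rm sep}(t)=0$, then $y_{\rm sep}$ extends holomorphically to the disc $|x|<R$, with values in $B$.*

*Proof.* The substitution

$$x(\tau)=\frac{\varepsilon}{1-e^{-\varepsilon\tau}}$$

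turns (11) into $dy/d\tau=F$. It maps the strip $0\le\operatorname{Im}\tau\le\pi/\varepsilon$, minus $\tau=0$, bijectively onto the closed lower half-plane minus $\{0,\varepsilon\}$. The upper edge goes to $(0,\varepsilon)$. The function $(1-e^{-\zeta})^{-1}-\zeta^{-1}$ is bounded for $|\operatorname{Im}\zeta|\le\pi$. So on the strip

$$
|x(\tau)-1/\tau|\le C\varepsilon
$$

with an absolute constant $C$.

Take $\tau$ in the strip with $|x(\tau)|<R$. Join it to the upper edge by the segment $\tau+\lambda e^{i\pi/4}$, $\lambda\ge0$. Since $0\le\arg\tau\le\pi$, every point of this segment has modulus at least $|\tau|/\sqrt2$. For small $\varepsilon$, we therefore have on the segment

$$|x|\le\sqrt2\,(R+C\varepsilon)+C\varepsilon<2R .$$

Continue $y_{\rm sep}$ from the upper edge down this segment. It follows the field $-e^{i\pi/4}F$, so it stays in $B$. The segments vary continuously with $\tau$. We thus obtain an analytic continuation, with values in $B$, to

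$$\{|x|<R,\ \operatorname{Im}x\le0\}\setminus\{0,\varepsilon\}.$$

Now $y_{\rm sep}$ is analytic at $\varepsilon$ by construction, and at $0$ by Lemma 2(a). The continuation agrees with these two real germs by the identity theorem. It is therefore real just to the left of $0$ and just to the right of $\varepsilon$. Since (11) is a real equation, it is real on all of $(-R,R)$. Schwarz reflection completes the proof. ∎

**Lemma 4.** *Either $A_{\rm sep}(t)\neq0$ for all $t<t_c$ close to $t_c$, or $y_{\rm sep}(x,t)$ extends holomorphically to a neighborhood of $(0,t_c)$ in $\mathbb C^2$.*

*Proof.* Suppose $A_{\rm sep}(t_j)=0$ for a sequence $t_j\uparrow t_c$. By Lemma 3 and Montel's theorem, we may assume that $y_{\rm sep}(\cdot,t_j)\to y_*$ locally uniformly in $|x|<R$.

For $i=0,1$, let $H^i$ be the Banach space of functions that are holomorphic in $|x|<R/2$ and $C^i$ up to the boundary. The map

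$$
T(y,t)=x(\varepsilon(t)-x)\,y'-F(x,y,t)
$$

is holomorphic from a neighborhood of $(y_*,t_c)$ in $H^1\times\mathbb C$ to $H^0$. We have $T(y_*,t_c)=0$ and $y_*(0)\in B$, which forces $y_*(0)=y_c$. The derivative of $T$ in $y$ at this point is

$$
Dh=-x^2h'-F_y(x,y_*,t_c)\,h .
$$

The operator $D$ is injective: since $F_y(0,y_c,t_c)\ne0$, the lowest-order Taylor term of a nonzero $h$ gives a nonzero term of $Dh$.

It is also Fredholm. Indeed, $h\mapsto x^2h'$ has one-dimensional kernel and range $\{f:f(0)=f'(0)=0\}$, and the second term is compact by Arzelà–Ascoli. Hence $D$ has a bounded left inverse $\Lambda$.

By the implicit function theorem, the zeros of $\Lambda T$ near $(y_*,t_c)$ form a holomorphic curve $t\mapsto y^t$. In particular, $y^{t_j}=y_{\rm sep}(\cdot,t_j)$ for large $j$. The holomorphic function $t\mapsto T(y^t,t)$ vanishes at these $t_j$, so it vanishes identically.

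For real $t<t_c$ close to $t_c$, the function $y^t$ is thus a solution of (11), holomorphic at $\varepsilon$, with $y^t(\varepsilon)\in B$. By uniqueness it equals $y_{\rm sep}(\cdot,t)$. ∎

Next we show that solutions above the separatrix reach $P_4$.

**Lemma 5.** *Let $t<t_c$ be close to $t_c$. Suppose that $y_{\rm in}$ extends analytically across $0$, and that the extension satisfies $y_{\rm in}>y_{\rm sep}$ for small $x>0$. Then (1) has a solution with all the properties stated in the Theorem.*

*Proof.* Put $h=y_{\rm in}-y_{\rm sep}>0$, and use the real time $\tau$ given by $d\tau=dx/(x(\varepsilon-x))$. Property 2 gives

$$\frac{dh}{d\tau}\ge c\,(h+h^3).$$

Since $\tau\to\infty$ as $x\uparrow\varepsilon$, we get $y_{\rm in}\to+\infty$ at some $x_1\in(0,\varepsilon)$. By Lemma 1 and the converse stated after (5), we have an analytic profile with $\rho>0$ from $z=0$ up to this point.

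At $\xi_1=\xi_0+x_1$ we have $q<0$ and $v,L,k>0$. Since $N\to v/L$, the orbit tends to $(\xi_1,U_1)$, where

$$
U_1=\frac{\xi_1v(v+\delta)}{L}>0,\qquad v^2-U_1=-\frac{qv}L>0,\qquad v^2+\delta q-U_1=-\frac{qk}L>0 .
$$

This is a regular point of (3) with $\dot U<0$. So the orbit passes through it analytically, at a finite value of $|z|$.

The functions $v^2$ and $v^2+\delta q$ are convex in $\xi$. Both have negative derivative at $\xi_1$, because $(v^2)'=-2\ell\delta v$ and $q'(\xi_1)\le2m\ell\delta\varepsilon$, with $\varepsilon$ small. Hence both are decreasing for $\xi\le\xi_1$. It follows that $v^2-U$ and $v^2+\delta q-U$ are positive on every rectangle

$$[-M,\xi_1]\times[0,U_1].$$

On such a rectangle, (3) is regular and $\dot U\le-cU$.

On the right side of the rectangle, $\dot\xi$ has the sign of $L(U-U_1)\le0$. On the left side $\dot\xi>0$ if $M$ is large, because the numerator is $\ell^2\delta^2M^3+O(M^2)$. So the orbit remains in the rectangle for all larger $|z|$, with $U>0$. There

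$$
\dot\xi=-\lambda\xi+O(U),\qquad \lambda=\frac{v(v+\delta)}{v^2-U}\ge c>0 .
$$

Thus $U$ and $\xi$ decay exponentially in $\log|z|$. Finally,

$$\dot U/U=-2r+O(|\xi|+U),\qquad \lambda=r+O(|\xi|+U).$$

Integrating gives $U\sim c|z|^{-2r}$ with $c>0$, and $\xi=O(|z|^{-r})$. These are the stated asymptotics. ∎

## 5. The inner solution is not always smooth

The next lemma is needed only for the second alternative of Lemma 4.

**Lemma 6.** *The function $A_{\rm in}$ is not identically zero on $(0,t_c)$.*

*Proof.* Suppose that it is, and let $t\downarrow0$. At $t=0$ we have $P(x,0,0)=0$, and the bracket in (7) equals $y\,(2-m+2y/m)$.

**The case $d\ge4$.** Here $y_0$ and $\mu$ are analytic at $t=0$, with

$$y_0(0)=\frac{m(m-2)}2>0,\qquad \mu(0)=\frac m2-1>0.$$

Also $P(x,y,0)<0$ for small $|x|$ and small $y>0$. So $y_{\rm in}(\cdot,0)$ stays away from $0$ as $x\uparrow0$, and it tends to $y_0(0)$ by (∗). Lemma 2 therefore applies on $[0,t_c)$, and $A_{\rm in}(0)=0$ by continuity.

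At $t=0$, then, $U$ is analytic at $\xi_0$, with $U=1$ and $U'=-2y_0\ne0$. So the function $\xi(s)$ of Lemma 1 continues analytically along $[0,1]$, including the endpoint $s=1$.

But at $t=0$ equation (9) is linear:

$$2s(1-s)\frac{d\xi}{ds}=1-(d-s)\xi .$$

Its solution $\xi=\sum c_js^j$ has $c_0=1/d$ and $c_j=\frac{2j-1}{2j+d}\,c_{j-1}$. The coefficients are positive and the radius of convergence is $1$. By Pringsheim's theorem, $s=1$ is a singular point, a contradiction.

**The case $d\in\{2,3\}$.** Now $y_0\to0$ and $\mu\to2/m-1\le1$. For $t>0$, the solution $y_{\rm in}$ is analytic at $0$ by assumption. We claim that its slope $y_1=y_{\rm in}'(0)$ tends to $0$.

As a polynomial in $(\xi,y,\delta)$,

$$
P=(2-m)y-(2\ell+m)\delta+O(y^2+\delta^2),
$$

and the linear part does not depend on $\xi$. Differentiating (6) at $x=0$ therefore gives

$$
(1-\mu)\,y_1=\frac{P_x(0,y_0,t)}{ab}=O(y_0^2+\delta^2).
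$$

For $d=3$ we have $\mu\to0$, and the claim follows. For $d=2$ we have $L=1+O(\delta)$ at $x=0$, and, up to errors $O(\delta^2)$,

$$
y_0=(2\ell+1)\delta,\qquad v=1-\ell\delta,\qquad a=b=1-(\ell+1)\delta.
$$

Then (8) gives $\mu=1+8(\ell+1)\delta+O(\delta^2)$. So $y_1=O(\delta)$, which proves the claim.

Write $y_{\rm in}=y_0+y_1x+x^2h(x)$, with $h$ analytic at $0$. Taylor's formula for $G$ gives

$$|xh'+(2-\mu)h|\le C$$

on a fixed small interval to the left of $0$, as long as $|xh|\le1$. The constant $C$ is independent of small $t$. Integrating from $0$ with the factor $|x|^{2-\mu}$ gives

$$|h|\le \frac{C}{2-\mu}\le2C.$$

If we also restrict to $|x|\le1/(4C)$, the condition $|xh|\le1$ persists by continuity. So the bound holds on an interval independent of $t$. Letting $t\to0$ yields

$$0<y_{\rm in}(x,0)\le2Cx^2.$$

However, $G(x,0,0)=0$. So at $t=0$, as $x\uparrow0$,

$$\frac{xy_{\rm in}'}{y_{\rm in}}\to G_y(0,0,0)=\frac2m-1\le1 .$$

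This forces $y_{\rm in}\ge c|x|^{3/2}$ near $0$, a contradiction. ∎

## 6. Proof of the Theorem

For each large integer $n$, let $t_n$ be the parameter near $t_c$ with $\mu(t_n)=n$. Then $t_n\uparrow t_c$. We find parameters accumulating at $t_c$ that satisfy the hypotheses of Lemma 5, treating the two alternatives of Lemma 4 in turn.

**Case 1: $A_{\rm sep}$ has no zeros near $t_c$.** Then it has constant sign there. By Lemma 2(c),

$$A_{\rm in}(t_n)=(-1)^nA_{\rm sep}(t_n).$$

So $A_{\rm in}$ has a zero in $(t_n,t_{n+1})$ for every large $n$. At this zero, $y_{\rm in}$ extends across $0$ as $y_{\rm an}$. Lemma 2(b) gives

$$
y_{\rm in}-y_{\rm sep}\sim-\frac{A_{\rm sep}}{\sin\pi\mu}\,x^\mu\qquad(x\downarrow0).
$$

Since $\sin\pi\mu$ has sign $(-1)^n$, this difference is positive for all large $n$ of one parity. Lemma 5 applies at the corresponding zeros.

**Case 2: $y_{\rm sep}$ is holomorphic near $(0,t_c)$.** Then $A_{\rm sep}=0$ near $t_c$. Fix a small $x_*<0$ and put

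$$g(t)=y_{\rm in}(x_*,t)-y_{\rm sep}(x_*,t).$$

By Lemma 1, $g$ is analytic at $t_c$.

If $g\equiv0$, then $y_{\rm in}=y_{\rm sep}$ on $[x_*,0)$ by uniqueness for ODEs. In that case $A_{\rm in}$ vanishes near $t_c$, and hence on $(0,t_c)$ by analyticity. This contradicts Lemma 6. So $g$ has a fixed sign $\omega=\pm1$ for $t<t_c$ close to $t_c$. By uniqueness again, $h=y_{\rm in}-y_{\rm sep}$ has sign $\omega$ on $[x_*,0)$.

At $t=t_n$, Lemma 2(c) gives $A_{\rm in}=0$. So $y_{\rm in}$ and $h$ are analytic at $0$. Subtracting the equations for $y_{\rm in}$ and $y_{\rm sep}$ gives

$$xh'=(n+O(x))\,h,$$

whence $h\sim cx^n$ with $c\ne0$. For small $x>0$, the sign of $h$ is therefore $(-1)^n\omega$. Lemma 5 applies at $t_n$ for all large $n$ of one parity.

In both cases we obtain a strictly increasing sequence of parameters tending to $t_c$. Since $r=1+\delta(t)$ increases strictly to $r_c$, the Theorem follows. ∎
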